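\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def \Q {\mathbb{Q}}
\def \Qbar {\overline{\mathbb{Q}}}
\def \Z {\mathbb{Z}}
\def \F {\mathbb{F}}
\def \PP {\mathbb{P}}
\def \O {\mathcal{O}}
\def \Car {\mathbf{C}}

\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{Hyperelliptic Jacobians with a torsion subgroup of large $p$-rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and let $\theta=\log\frac{p+1}{2}/\log p$. We prove that the rational $p$-torsion in the Jacobian of a hyperelliptic curve of genus $g$, with good reduction over an unramified extension of $\Q_p$, has rank at most $4(g+1)^\theta$. The exponent is optimal, and for infinitely many $g$ we determine the largest possible rank exactly. This is a power saving over the Weil pairing bound, and it applies to every hyperelliptic curve over $\Q$ with good reduction at $p$. We deduce a sublinear bound for the geometric Mordell--Weil rank of $j$-invariant $0$ elliptic curves over $\Q(t)$ with good reduction at a fixed prime $p\equiv 1\pmod 3$. We also prove the Brumer--Silverman bound for $p$-ranks of class groups of function fields of characteristic $p$.
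\end{abstract}

\thanks{2020 {\it Mathematics Subject Classification}: Primary 11G30; Secondary 11G05, 11R29, 14H40}

\maketitle

\section{Introduction}

This paper concerns how large the rational $p$-torsion of a hyperelliptic Jacobian can be in terms of the genus. Let $p$ be an odd prime, let $K$ be the completion of the maximal unramified extension of $\Q_p$, and put
\[
\lambda=\frac{p+1}{2},\qquad \theta=\frac{\log\lambda}{\log p}<1.
\]

\begin{theorem}\label{main}
For $g\geq 2$, let $R_p(g)$ be the maximum of $\rk_p\Jac(C)[p](K)$ over all hyperelliptic curves $C$ of genus $g$ over $K$ with good reduction. Then
\[
R_p(g)\leq 4(g+1)^\theta.
\]
If $2g+3=p^h$ is a power of $p$, then
\[
R_p(g)=\lambda^h-2=(2g+3)^\theta-2.
\]
\end{theorem}

For example, when $p=3$ we have $\theta=0.6309\ldots$, and the largest ranks in genus $3$, $12$, $39$ and $120$ are $2$, $6$, $14$ and $30$. Over $\Q_p$ itself one can save a further power of the logarithm.

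\begin{theorem}\label{overQ}
If $C$ is a hyperelliptic curve of genus $g\geq2$ over $\Q$ or $\Q_p$ with good reduction at $p$, then
\[
\rk_p\Jac(C)[p](\Q_p)\ll_p (g/\log g)^\theta.
\]
For the curves $y^2=t^{p^h-1}+1$ with $h$ large, this rank is $\gg_p g^\theta/\log g$.
\end{theorem}

The interest of these ranks comes from class groups. Levin \cite{Levin} and Gillibert and Levin \cite{GL} showed how to specialize rational torsion in a hyperelliptic Jacobian to ideal classes of quadratic fields, and asked whether $\rk_p\Jac(C)[p](\Q)$ is unbounded. Levin, Yan and Wiljanen \cite{LYW} obtained $3$-ranks $3$, $4$ and $5$ in genus $4$, $4$ and $14$, and raised the problem of minimizing the genus for a given rank. The upper bound recorded there is $g$, from the Weil pairing. They leave open whether $3$-rank $3$ occurs in genus $3$; by Theorem \ref{main}, any such curve has bad reduction at $3$. We do not decide whether the ranks over $\Q$, or the $p$-ranks of quadratic number fields, are unbounded. Theorems \ref{main} and \ref{overQ} find the true exponent in the corresponding $p$-adic problem for curves with good reduction.

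The closest earlier work that we know of is that of Dwork and Ogus \cite{DO} and Oort and Sekiguchi \cite{OS}. They showed that the canonical lifting of an ordinary Jacobian, which has $p$-torsion of the extreme rank $g$ over $K$, is in general not a Jacobian. We have not found an earlier bound of the form $o(g)$.

The proof passes through three stages:
\begin{multline*}
\text{$p$-torsion line bundles modulo $p^2$}\longrightarrow\text{relations among logarithmic differentials}\\
\longrightarrow\text{a saving of about $\lambda/p$ at each of $\log g/\log p$ scales}.
\end{multline*}
Torsion points reduce to logarithmic differentials $\omega_1,\ldots,\omega_r$ on the special fiber. Comparing local lifts of Frobenius, as in the work of Raynaud \cite{Raynaud} and Deligne and Illusie \cite{DI}, we show that a relation $\sum c_i(t)\omega_i=0$ of small degree forces a second relation $\sum c_i(t)^p\omega_i=0$. An elementary dimension count then bounds $r$.

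The method is not limited to double covers. If $\pi:C_0\to\PP^1$ is a finite map of degree $n\geq 2$ from a curve of genus $g$, then
\[
\pi_*\O_{C_0}\cong\O\oplus\O(-e_1)\oplus\cdots\oplus\O(-e_{n-1}),\qquad 1\leq e_1\leq\cdots\leq e_{n-1},
\]
where the \emph{scrollar invariants} $e_i$ have sum $g+n-1$. For an integer $\kappa\geq 1$ put
\[
\lambda_\kappa=\frac{\kappa p+1}{\kappa+1},\qquad \theta_\kappa=\frac{\log\lambda_\kappa}{\log p}<1,
\]
so that $\lambda_1=\lambda$ and $\theta_1=\theta$. The general form of our bound is the following.

\begin{theorem}\label{general}
Let $C$ be a curve over $K$ with good reduction $C_0$. Let $\pi:C_0\to\PP^1$ have degree $n\geq2$ prime to $p$, and suppose that $e_{n-1}\leq\kappa e_1$. Then
\[
\rk_p\Jac(C)[p](K)\leq 2(n-1)(\kappa+1)\,e_1^{\theta_\kappa}.
\]
If $\pi$ has no intermediate covers, for instance if $n$ is prime, one may take $\kappa=n-1$.
\end{theorem}

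The curves in \cite{LYW} come from Mestre's $j$-invariant $0$ elliptic curves of large rank over $\Q(t)$ \cite{Mestre}. Theorem \ref{general} also limits the ranks of such curves, even after extending the constants to $\Qbar$.

\begin{theorem}\label{elliptic}
Let $p\equiv 1\pmod 3$, and let $f\in\Z[t]$ have degree $d\geq1$. Suppose that $f \bmod p$ is squarefree of degree $d$. Then the elliptic curve $E:y^2=x^3+f(t)$ satisfies
\[
\rk E(\Qbar(t))\leq 120\,\lceil d/6\rceil^{\theta_5}.
\]
\end{theorem}

For $p=7$ the exponent is $\log 6/\log 7=0.920\ldots$. Hodge theory gives only the linear bound $10\lceil d/6\rceil-2$. Brumer's bound \cite{Brumer} saves a logarithm for the rank over $\F_p(t)$, and hence over $\Q(t)$, but it does not apply to the geometric rank.

Our last result concerns class groups. Brumer and Silverman \cite{BS} asked whether the $\ell$-rank of the class group of a number field of fixed degree and discriminant $D$ is $O(\log|D|/\log\log|D|)$, the size produced by genus theory. The weaker bound $o(\log |D|)$ follows from a result announced by Alp\"oge (see \cite[\S7]{Kimura}). For function fields of bounded degree over $\F_q(t)$ the analogous prediction is $O(g/\log g)$, and Setayesh and Tsimerman \cite{ST} found quadratic examples of this size with $\ell$ odd and different from the characteristic. We prove the prediction when $\ell$ equals the characteristic. Write $\Cl(L)$ for the group of divisor classes of degree $0$ of a function field $L$.

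\begin{theorem}\label{ff}
Fix a power $q$ of $p$. Let $L$ be an extension of $\F_q(t)$ of degree $n$, with constant field $\F_q$ and genus $g$. Then, as $g/n\to\infty$,
\[
\rk_p\Cl(L)\leq(1+o(1))\frac{g}{\log_q(g/n)}.
\]
There are infinitely many quadratic extensions $L$ of $\F_3(t)$ with
\[
\rk_3\Cl(L)\geq\left(\tfrac12+o(1)\right)\frac{g}{\log_3g}.
\]
\end{theorem}

Section \ref{sFrob} derives the relations among logarithmic differentials, and Section \ref{sPoly} contains the dimension count. These are combined in Section \ref{sGeneral} to give Theorem \ref{general}. Sections \ref{sEll} and \ref{sFF} treat elliptic curves and function fields. The latter also supplies the examples needed in Section \ref{sMain}, where Theorems \ref{main} and \ref{overQ} are proved.

\section{Frobenius lifts, torsion line bundles, and logarithmic differentials}\label{sFrob}

Curves are smooth, projective and geometrically connected. We write $k=\overline{\F}_p$ and $W=W(k)$, so that $K=W[1/p]$. A curve has good reduction if it is the generic fiber of a smooth proper model. For a finite abelian group $A$ we put $\rk_pA=\dim_{\F_p}A[p]$.

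We use two standard facts. The first concerns the Cartier operator $\Car$ on rational differentials of a curve $C_0$ over $k$. It is additive, preserves regular differentials, and satisfies $\Car(x^p\omega)=x\,\Car(\omega)$. Suppose that a line bundle with transition functions $g_{ab}$ has trivial $p$th power, so that $g_{ab}^p=u_a/u_b$ for units $u_a$. Then the forms $\dlog u_a$ glue, and this defines an isomorphism
\begin{equation}\label{serre}
\Pic(C_0)[p]\xrightarrow{\ \sim\ }\{\omega\in H^0(C_0,\Omega^1)\mid \Car\omega=\omega\}
\end{equation}
\cite[Prop.~10]{Serre}. It is Galois equivariant if $C_0$ is defined over a finite field. An $\F_p$-basis of the right side is a $k$-basis of the largest subspace of $H^0(C_0,\Omega^1)$ on which $\Car$ is bijective. The second fact is that, since $p$ is odd, reduction is injective on the torsion sections of an abelian scheme over $W$ \cite[Appendix]{Katz}.

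\begin{lemma}\label{key}
Let $\mathcal{C}$ be a smooth proper curve over $W/p^2$ with special fiber $C_0$. Let $\mathcal{L}_1,\ldots,\mathcal{L}_r\in\Pic(\mathcal{C})[p]$, and let $\omega_1,\ldots,\omega_r$ be the differentials attached to their reductions. Let $D$ be a divisor on $C_0$, and let $c_1,\ldots,c_r\in H^0(C_0,\O(D))$ satisfy $\sum c_i\omega_i=0$. Then
\[
\sum c_i^p\omega_i=dz\qquad\text{for some } z\in H^0(C_0,\O(pD)).
\]
\end{lemma}

\begin{proof}
Cover $\mathcal{C}$ by affine open sets $U_a$ on which every $\mathcal{L}_i$ is trivial. By smoothness, $U_a$ has an endomorphism $\phi_a$ lifting the absolute Frobenius. For a local function $x$ with reduction $\bar x$, the formulas
\[
\phi_a(x)-\phi_b(x)=p\,\xi_{ab}(d\bar x),\qquad d\phi_a(x)=p\,\zeta_a(d\bar x)
\]
define additive maps $\xi_{ab}:\Omega^1_{C_0}\to\O_{C_0}$ on $U_a\cap U_b$ and $\zeta_a:\Omega^1_{C_0}\to\Omega^1_{C_0}$ on $U_a$, with
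\[
\xi_{ab}(c\omega)=c^p\xi_{ab}(\omega),\qquad \zeta_a(c\omega)=c^p\zeta_a(\omega).
\]
Indeed, after division by $p$, each left side is an additive function $\partial$ of $\bar x$ satisfying $\partial(\bar x\bar y)=\bar x^p\partial\bar y+\bar y^p\partial\bar x$. The maps extend to rational differentials, with the same rules.

Consider one of the line bundles, with transition functions $g_{ab}$ and units $u_a$ on $U_a$ such that $u_a=g_{ab}^pu_b$. Its differential is $\omega=\dlog\bar u_a$. Define a regular function $z_a$ on the special fiber of $U_a$ by
\begin{equation}\label{delta}
\phi_a(u_a)=u_a^p(1+pz_a).
\end{equation}
Since $\phi_b(g_{ab})/g_{ab}^p\equiv1\pmod p$, its $p$th power is $1$ modulo $p^2$. Therefore $\phi_b(u_a)=u_a^p(1+pz_b)$. Subtracting this from \eqref{delta}, and also taking the logarithmic derivative of \eqref{delta}, we obtain
\begin{equation}\label{two}
\xi_{ab}(\omega)=z_a-z_b,\qquad \zeta_a(\omega)=\omega+dz_a.
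\end{equation}

Let $z_{i,a}$ be the functions obtained in this way from $\mathcal{L}_i$, and put $Z_a=\sum_ic_i^pz_{i,a}$. This is a section of $\O(pD)$ over $U_a$. By \eqref{two},
\[
Z_a-Z_b=\xi_{ab}\Bigl(\sum c_i\omega_i\Bigr)=0,\qquad \sum c_i^p\omega_i+dZ_a=\zeta_a\Bigl(\sum c_i\omega_i\Bigr)=0.
\]
So the functions $-Z_a$ glue to the required section $z$.
\end{proof}

\section{Polynomial vectors whose relations are stable under Frobenius}\label{sPoly}

In this section $s$, $\kappa$ and $e$ are positive integers, and $v_1,\ldots,v_r\in k[t]^s$ are linearly independent over $k$. The degree of a vector is the largest degree of its entries. We assume that $\deg v_i<\kappa e$ for all $i$, and that for all $c_1,\ldots,c_r\in k[t]$ of degree less than $e/p$,
\begin{equation}\label{stable}
\sum c_iv_i=0\quad\Longrightarrow\quad\sum c_i^pv_i=0.
\end{equation}
For $j\geq0$ and $m\geq 0$, let
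\[
V_j(m)=\Bigl\{\sum c_i^{p^j}v_i\Bigm| c_i\in k[t],\ \deg c_i<m\Bigr\}.
\]
This is the $k$-span of the vectors $t^{\nu p^j}v_i$ with $0\leq\nu<m$. Put
\[
m_j=\lceil e/p^j\rceil,\qquad H_j=\dim V_j(m_j),\qquad H_j'=\dim V_j(m_{j+1}),
\]
and let $\rho_j$ be the dimension of the span of $v_1,\ldots,v_r$ over the field $k(t^{p^j})$.

\begin{lemma}\label{three}
For all $j\geq 0$,
\begin{align}
H_{j+1}&\leq H_j',\label{i1}\\
H_j'&\leq H_j-(m_j-m_{j+1})\rho_j,\label{i2}\\
H_j'&\leq(\kappa m_j+m_{j+1}-1)\rho_j.\label{i3}
\end{align}
\end{lemma}

\begin{proof}
The space of tuples $(c_i)$ with $\deg c_i<m_{j+1}$ maps semilinearly onto both $V_j(m_{j+1})$ and $V_{j+1}(m_{j+1})$. For such a tuple $\deg c_i^{p^j}<e/p$, so by \eqref{stable} the kernel of the first map lies in the kernel of the second. As $k$ is perfect, \eqref{i1} follows.

Put $T=t^{p^j}$. Multiplication by $T$ maps $V_j(m+1)/V_j(m)$ onto $V_j(m+2)/V_j(m+1)$, so the dimensions of these quotients do not increase with $m$. Also $\dim V_j(m)\geq m\rho_j$ for every $m$. Hence every quotient has dimension at least $\rho_j$, which gives \eqref{i2}.

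For $\nu\geq0$, let $M_\nu$ be the space of polynomial vectors of degree less than $\nu p^j$ in the $k(T)$-span of the $v_i$. Thus $M_0=0$. Suppose that $x_1,\ldots,x_l\in M_\nu$ satisfy a nontrivial relation $\sum a_i(T)x_i=0$ with $a_i\in k[T]$. Let $\delta$ be the largest degree in $T$ of the $a_i$, and let $\alpha_i$ be the coefficient of $T^\delta$ in $a_i$. Then $T^\delta\sum\alpha_ix_i$ has degree less than $(\delta-1+\nu)p^j$, so $\sum\alpha_ix_i\in M_{\nu-1}$. This shows that $\dim M_\nu/M_{\nu-1}\leq\rho_j$, and hence that $\dim M_\nu\leq\nu\rho_j$. Since $\deg v_i<\kappa m_jp^j$, the space $V_j(m_{j+1})$ lies in $M_\nu$ for $\nu=\kappa m_j+m_{j+1}-1$. This proves \eqref{i3}.
\end{proof}

\begin{theorem}\label{growth}
Let $J\geq0$ be the least integer with $p^J\geq e$. Then
\begin{equation}\label{Hj}
H_j\leq 2s(\kappa+1)e\,(\lambda_\kappa/p)^j,\qquad 0\leq j\leq J.
\end{equation}
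In particular, $r\leq 2s(\kappa+1)e^{\theta_\kappa}$.
\end{theorem}

\begin{proof}
Eliminate $\rho_j$ between \eqref{i2} and \eqref{i3}, and use \eqref{i1} and the inequality $m_{j+1}-1\leq m_j/p$. This gives
\[
H_{j+1}\leq\frac{\kappa m_j+m_{j+1}-1}{(\kappa+1)m_j-1}\,H_j\leq\frac{\lambda_\kappa}{p}\left(1+\frac1{(\kappa+1)m_j-1}\right)H_j.
\]
For $j<J$ we have $m_j\geq p^{J-1-j}+1$. Therefore
\[
\sum_{j<J}\frac1{(\kappa+1)m_j-1}\leq\sum_{i\geq0}\frac1{2\cdot3^i+1}<\frac7{12}<\log2.
\]
The vectors in $V_0(e)$ have degree less than $(\kappa+1)e$, so $H_0\leq s(\kappa+1)e$, and \eqref{Hj} follows. Finally $m_J=1$, so $H_J=r$, and $(\lambda_\kappa/p)^J=p^{J(\theta_\kappa-1)}\leq e^{\theta_\kappa-1}$.
\end{proof}

\section{Proof of Theorem \ref{general}}\label{sGeneral}

\begin{proof}[Proof of Theorem \ref{general}]
Let $\mathcal{C}$ be the smooth proper model of $C$ over $W$. It has a section, so $\Jac(C)(K)=\Pic^0(\mathcal{C})$. Choose a basis $\mathcal{L}_1,\ldots,\mathcal{L}_r$ of the $p$-torsion of this group. By the two facts recalled in Section \ref{sFrob}, the associated differentials $\omega_1,\ldots,\omega_r$ on $C_0$ are linearly independent over $k$.

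Let $t$ be the coordinate on $\PP^1$ and let $F=\pi^*(\infty)$. Suppose that $\sum c_i\omega_i=0$, where the $c_i\in k[t]$ have degree at most $\nu<e_1/p$. By Lemma \ref{key},
\[
\sum c_i^p\omega_i=dz,\qquad z\in H^0(C_0,\O(p\nu F)).
\]
Since $p\nu<e_1$, the splitting of $\pi_*\O_{C_0}$ shows that $z\in k[t]$. Now take traces to $\PP^1$. The trace of $\omega_i$ is a regular differential on $\PP^1$, so it vanishes, and we get $n\,dz=0$. As $p\nmid n$, we conclude that $\sum c_i^p\omega_i=0$.

By duality,
\[
\pi_*\Omega^1_{C_0}\cong\O(-2)\oplus\O(e_1-2)\oplus\cdots\oplus\O(e_{n-1}-2).
\]
This identifies the rational differentials with $k(t)^n$, linearly over $k(t)$. The first coordinate of $\omega_i$ is zero, and the others form a vector $v_i\in k[t]^{n-1}$ of degree at most $e_{n-1}-2<\kappa e_1$. We have just verified \eqref{stable} with $e=e_1$. Theorem \ref{growth}, with $s=n-1$, gives the stated bound.

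For the last assertion, choose $x\in H^0(C_0,\O(e_1F))$ outside $k(t)$. If $\pi$ has no intermediate covers, then $1,x,\ldots,x^{n-1}$ are independent over $k(t)$. They are sections of $(\pi_*\O_{C_0})((n-1)e_1)$, so this bundle has no summand of negative degree. Hence $e_{n-1}\leq(n-1)e_1$.
\end{proof}

\section{Ranks of $j$-invariant $0$ elliptic curves over $\Qbar(t)$}\label{sEll}

Points of $E$ give $p$-torsion over $K$ in the Jacobian of a cyclic sextic cover of the line, to which Theorem \ref{general} applies.

\begin{proof}[Proof of Theorem \ref{elliptic}]
Let $C$ be the curve $w^6=f(t)$ over $K$. The normalization of $\PP^1_W$ in $K(C)$ is smooth over $W$, because $p\nmid6$ and the roots of $f$ and the point $\infty$ remain distinct modulo $p$. So $C$ has good reduction. On the special fiber, a basis of $H^0(\O(\nu F))$ is given by the functions $t^aw^i$ with $a\geq0$, $0\leq i\leq5$ and $a+id/6\leq\nu$. Thus $e_i=\lceil id/6\rceil$, and Theorem \ref{general} with $n=6$ and $\kappa=5$ gives
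\begin{equation}\label{sixty}
\rk_p\Jac(C)[p](K)\leq60\lceil d/6\rceil^{\theta_5}.
\end{equation}

Let $E_0$ be the curve $y^2=x^3+1$, and embed $\Qbar$ in $\overline K$. A nonzero point $(x,y)\in E(\Qbar(t))$ gives a morphism $(x/w^2,y/w^3):C\to E_0$ over $\overline K$. It is nonconstant, since $w^2,w^3\notin\overline K(t)$ and $(x,y)\neq(0,0)$. We obtain an injective homomorphism
\[
E(\Qbar(t))\hookrightarrow\Hom_{\overline K}(\Jac(C),E_0).
\]
The group on the right has rank $2\mu$, where $\mu$ is the multiplicity of $E_0$ as an isogeny factor of $\Jac(C)$. Choose a homomorphism $E_0^\mu\to\Jac(C)$ with finite kernel. It is defined over $K$: both varieties have good reduction and $k$ is algebraically closed, so the Galois group of $K$ acts trivially on their $\ell$-adic Tate modules for $\ell\neq p$.

In $\operatorname{End}(E_0)=\Z[\zeta_3]$ we can write $p=\varpi\bar\varpi$, where $\varpi$ acts by a unit of $W$ on the tangent space. The kernel of $\varpi^m$ is then \'etale over $W$, hence constant, and it is cyclic of order $p^m$. So $E_0(K)$ contains $\Q_p/\Z_p$. A quotient of $(\Q_p/\Z_p)^\mu$ by a finite subgroup is again isomorphic to $(\Q_p/\Z_p)^\mu$. Therefore $\mu\leq\rk_p\Jac(C)[p](K)$, and the theorem follows from \eqref{sixty}.
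\end{proof}

\section{$p$-torsion in class groups of function fields}\label{sFF}

Over a finite field, the Cartier operator alone excludes certain short relations.

\begin{lemma}\label{vandermonde}
Let $C_0$ be a curve over $\F_q$ and let $t\in\F_q(C_0)$ be nonconstant. Let $\omega_1,\ldots,\omega_r$ correspond under \eqref{serre} to independent points of $\Jac(C_0)[p](\F_q)$. Then for every $j\geq0$, the $(j+1)r$ differentials
\[
t^{\nu q^j}\omega_i,\qquad 0\leq\nu\leq j,\quad 1\leq i\leq r,
\]
are linearly independent over $k$.
\end{lemma}

\begin{proof}
They are defined over $\F_q$, so it suffices to prove independence over $\F_q$. Suppose that $\sum_\nu t^{\nu q^j}\eta_\nu=0$, where each $\eta_\nu$ lies in the $\F_q$-span of the $\omega_i$. If $q=p^u$, then $\Car^u$ is $\F_q$-linear and fixes each $\eta_\nu$. Applying it repeatedly gives
\[
\sum_{\nu=0}^j\bigl(t^{q^l}\bigr)^\nu\eta_\nu=0,\qquad l=0,\ldots,j.
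\]
This is a Vandermonde system in the distinct functions $t^{q^l}$, so every $\eta_\nu$ is zero.
\end{proof}

All of our lower bounds come from the following family, whose Cartier operator is computed in the classical way.

\begin{lemma}\label{digits}
Let $G\in\F_p[X]$ be squarefree of degree $1$ or $2$, with $G(0)\neq0$, and write $G^{(p-1)/2}=\sum_{i=0}^{p-1}b_iX^i$. Let $N=p^h-1$, and let $C_0$ be the curve $y^2=G(t^N)$, which has genus $g=\frac12N\deg G-1$. For $1\leq a\leq g$, put $\gamma_a=b_{a_0}\cdots b_{a_{h-1}}$, where $a_0,\ldots,a_{h-1}$ are the base $p$ digits of $a$. Then
\begin{align*}
\rk_p\Jac(C_0)[p](k)&=\#\{a\mid\gamma_a\neq0\},\\
\rk_p\Jac(C_0)[p](\F_p)&\geq\frac{\#\{a\mid\gamma_a=1\}-2p^{h/2}}{h}.
\end{align*}
\end{lemma}

\begin{proof}
A basis of the regular differentials is
\[
\eta_a=\frac{t^a}{y}\frac{dt}{t}=y^{-p^h}G(t^N)^{N/2}\,t^a\frac{dt}t,\qquad1\leq a\leq g.
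\]
The operator $\Car^h$ sends $t^b\,dt/t$ to $t^{b/p^h}dt/t$ if $p^h\mid b$, and to $0$ otherwise. The exponents that occur are $a+Nl$ with $0\leq l\leq N$, and such an exponent is divisible by $p^h$ only when $l=a$. The coefficient of $X^a$ in
\[
G(X)^{N/2}=\prod_{i=0}^{h-1}G(X^{p^i})^{(p-1)/2}
\]
is $\gamma_a$. Hence $\Car^h\eta_a=\gamma_a\eta_a$, and the first formula follows from \eqref{serre}.

The same calculation with $p$ in place of $p^h$ shows that $\Car\eta_a$ involves only those $\eta_{a'}$ with $pa'\equiv a\pmod N$. There is at most one such $a'$, and its digits are a cyclic shift of those of $a$. So $\Car$ permutes the lines $\F_p\eta_a$ with $\gamma_a=1$ by shifting digits. Every orbit of length $h$ gives a nonzero fixed differential $\sum_{i<h}\Car^i\eta_a$ over $\F_p$, and different orbits give independent differentials. At most $\sum_{1\leq l\leq h/2}p^l\leq2p^{h/2}$ indices lie in shorter orbits.
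\end{proof}

\begin{proof}[Proof of Theorem \ref{ff}]
Let $C_0$ be the curve with function field $L$, so that $\Cl(L)=\Jac(C_0)(\F_q)$, and let $r=\rk_p\Cl(L)$. The differentials in Lemma \ref{vandermonde} have poles bounded by $jq^j$ times the polar divisor of $t$. By Riemann--Roch,
\[
(j+1)r\leq g+njq^j\qquad\text{for all }j\geq0.
\]
Put $x=\log_q(g/n)$ and take $j=\lfloor x-2\log_qx\rfloor$. For large $x$ we have $njq^j\leq g/x$ and $j+1=(1+o(1))x$, which proves the upper bound.

For the examples, apply Lemma \ref{digits} with $p=3$ and $G=X^2+X-1$. Here $g=3^h-2$, and $\gamma_a=1$ exactly when $a$ has an even number of zero digits. There are $(3^h+1)/2$ such strings of $h$ digits, of which at most two fall outside $1\leq a\leq g$. So the $3$-rank is at least $(\frac12+o(1))3^h/h$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{overQ}}\label{sMain}

It remains to lift the torsion in one of these families to characteristic $0$, and to run the dimension count without any loss.

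\begin{lemma}\label{lift}
Let $N=p^h-1$, let $C$ be the curve $y^2=t^N+1$ over $\Q_p$, and let $C_0$ be its reduction. Then reduction gives isomorphisms
\[
\Jac(C)[p](K)\cong\Jac(C_0)[p](k),\qquad\Jac(C)[p](\Q_p)\cong\Jac(C_0)[p](\F_p).
\]
\end{lemma}

\begin{proof}
The cyclic group $\mu_N(W)$ acts on the smooth model over $W$ by scaling $t$, and hence on the $p$-divisible group $\mathcal{G}$ of its Jacobian. Since $p\nmid N$, its group ring over $\Z_p$ is a product of discrete valuation rings $R$, and $\mathcal{G}=\prod_R\mathcal{G}_R$ accordingly. The group acts on the regular differentials through the characters $\zeta\mapsto\zeta^a$ with $1\leq a\leq g$. It therefore acts on $H^1$ through the characters with exponents $\pm1,\ldots,\pm g$, which are distinct because $g<N/2$. So the Tate module of $\mathcal{G}_R$ is free of rank at most $1$ over $R$.

The Tate module of the maximal \'etale quotient of $\mathcal{G}_R$ is a torsion-free quotient of this $R$-module, so it is zero or the whole module. Thus every $\mathcal{G}_R$ is connected or \'etale. The \'etale factors are constant over $W$ and contain all the $k$-points of $\mathcal{G}$. This proves that the first map is surjective, and we already know that it is injective. Taking invariants under Frobenius gives the second isomorphism.
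\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The reduction of a hyperelliptic curve with good reduction has a map of degree $2$ to $\PP^1$, and its only scrollar invariant is $e_1=g+1$. Theorem \ref{general} with $n=2$ and $\kappa=1$ gives $R_p(g)\leq4(g+1)^\theta$.

Now let $2g+3=p^h$. The proof of Theorem \ref{general} places us in the setting of Section \ref{sPoly}, with $s=\kappa=1$, $e=(p^h-1)/2$ and $\deg v_i\leq g-1$. For $1\leq j\leq h$ we have $m_j=(p^{h-j}+1)/2$. We claim that
\begin{equation}\label{exact}
H_j\leq\lambda^jp^{h-j}-2,\qquad1\leq j\leq h.
\end{equation}
The space $V_0(m_1)$ consists of polynomials of degree at most $g+m_1-2$. By \eqref{i1}, $H_1\leq g+m_1-1=\lambda p^{h-1}-2$. Suppose that \eqref{exact} holds for some $j<h$, and note that
\[
m_j-m_{j+1}=(p-\lambda)p^{h-j-1},\qquad m_j+m_{j+1}-1=\lambda p^{h-j-1}.
\]
If $\rho_j\geq\lambda^j$, then \eqref{i1} and \eqref{i2} give
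\[
H_{j+1}\leq\lambda^jp^{h-j}-2-\lambda^j(p-\lambda)p^{h-j-1}=\lambda^{j+1}p^{h-j-1}-2.
\]
If $\rho_j\leq\lambda^j-1$, then \eqref{i1} and \eqref{i3} give
\[
H_{j+1}\leq(\lambda^j-1)\lambda p^{h-j-1}\leq\lambda^{j+1}p^{h-j-1}-2,
\]
because $\lambda\geq2$. This proves \eqref{exact}. Since $m_h=1$, we get $r=H_h\leq\lambda^h-2$.

For the reverse inequality take the curve of Lemma \ref{lift}, which has genus $g=N/2-1$. Apply Lemma \ref{digits} with $G=X+1$. Then $b_i=\binom{(p-1)/2}{i}$, so $\gamma_a\neq0$ exactly when every digit of $a$ is at most $(p-1)/2$. There are $\lambda^h$ such strings of digits. They represent integers between $0$ and $N/2$, and only these two endpoints lie outside $1\leq a\leq g$. Hence $\rk_p\Jac(C)[p](K)=\lambda^h-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{overQ}]
The hyperelliptic quotient of the reduction is a conic over $\F_p$, so the degree $2$ function $t$ can be chosen over $\F_p$. Run the argument of Section \ref{sGeneral} with a basis of $\Jac(C)[p](\Q_p)$, of size $r$. Let $j$ be the largest integer with $jp^j\leq g$. Then $m_j\geq j+1$ and $j\leq J$, so Lemma \ref{vandermonde} and \eqref{Hj} give
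\[
(j+1)r\leq H_j\leq4(g+1)(\lambda/p)^j.
\]
By maximality, $g+1\leq(j+1)p^{j+1}$, and so $r\leq4p\lambda^j=4p\,(p^j)^\theta$. The two inequalities defining $j$ also give $p^j\ll_pg/\log g$. This proves the upper bound.

For the lower bound take $G=X+1$ again, so that $b_0=1$. The elements $b_0,\ldots,b_{\lambda-1}$ generate a subgroup of $\F_p^*$. The set of products of $l$ of them grows strictly with $l$ until it is the whole subgroup, so every element of the subgroup is a product of $p-2$ of them. Hence any $h-p+2$ digits less than $\lambda$ can be completed to a string of $h$ such digits with $\prod b_{a_i}=1$. At least $\lambda^{h-p+2}-2$ indices therefore have $\gamma_a=1$. Since $\lambda>\sqrt p$, Lemmas \ref{digits} and \ref{lift} give, for large $h$,
\[
\rk_p\Jac(C)[p](\Q_p)\gg_p\lambda^h/h\gg_p g^\theta/\log g.\qedhere
\]
\end{proof}

\end{document}
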